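\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\KK{\mathbb K}
\newcommand\PP{\mathbb P}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cH{\mathcal H}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Hom{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Line bundles on curves whose sections have many zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}
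\maketitle

\begin{abstract}
Let $C$ be a smooth projective curve of genus $g\geq 2$ over an algebraically
closed field $K$ of characteristic zero. For an ample line bundle $L$ on $C$, let
$\nu(L)$ be the least number of distinct zeros of a nonzero section of a positive
power of $L$. One always has $\nu(L)\leq g$. Koll\'ar conjectured that equality
holds for most $L$, and singled out the case $K=\Qb$. We prove his conjecture in
characteristic zero: if the powers of $M\in\Pic^0(C)$ are Zariski dense, then for
every ample $L$ one has $\nu(L\otimes M^n)=g$ for all but finitely many $n$. Over
$\Qb$ we show more, namely that at least $g$ of the zeros have height at least a
constant times $n^2$. The proof rests on an inequality for points of abelian
varieties whose heights have different orders of magnitude. Finally, we give
applications to space curves and to zero-cycles, and we deduce a stronger
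conjecture of Koll\'ar, again in characteristic zero, from the recently announced
Zilber--Pink theorem for abelian varieties.
\end{abstract}

\section*{Introduction}

Let $C$ be a smooth cubic in $\PP^2$. The tangent line at a flex meets $C$ in one
point only. Abel's theorem suggests that in higher genus such a degree of contact
should be exceptional. Indeed, let $C$ be a smooth projective curve of genus
$g\geq 2$ over an algebraically closed field $K$, and let $L$ be a line bundle of
degree $d>0$ on $C$. A section of $L^m$ with no zeros outside $p_1,\ldots,p_k$
exists precisely when
\begin{equation}\label{abel}
L^m\cong\cO_C(m_1p_1+\cdots+m_kp_k)
\end{equation}
for some integers $m_i\geq 0$. For fixed multiplicities these are $g$ conditions on
$k$ points. Let $\nu(L)$ be the least $k$ for which \eqref{abel} has a solution
with $m\geq 1$. The bundles with $\nu(L)<g$ lie on countably many proper closed
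subsets of $\Pic^d(C)$. Hence, if $K$ is uncountable, $\nu(L)\geq g$ for very
general $L$. At the other extreme, if $K=\overline{\mathbb F}_p$ then $\Pic^0(C)$
is a torsion group and $\nu(L)=1$ for every $L$.

In his work on the reconstruction of varieties from their Zariski topology (see
\cite{Ko}, \cite{KLOS}), Koll\'ar conjectured that $\nu(L)\geq g$ for ``most''
ample $L$ whenever $K\neq\overline{\mathbb F}_p$ (\cite{Ko}, Conjecture 16). He
named $\Qb$ as probably the most interesting open case. He proved the analogous
statement for nodal rational curves, and found a curve and a line bundle over $\Qb$
with $\nu(L)\geq 2$ (\cite{Ko}, (164) and (162)). The difficulty is that in
\eqref{abel} there is no bound on the multiplicities, nor on the degrees or the
heights of the points $p_i$.

We prove this conjecture over all algebraically closed fields of characteristic
zero. Call $M\in\Pic^0(C)$ \emph{nondegenerate} if its powers are Zariski dense in
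$\Pic^0(C)$; such bundles always exist. Theorem \ref{main} below asserts that, for
every ample $L$ and every nondegenerate $M$,
$$\nu(L\otimes M^n)=g\quad\text{for all but finitely many }n\in\mathbb Z.$$
It also gives a density statement in finitely generated subgroups of $\Pic^0(C)$.
Over $\Qb$ one can say more. By Theorem \ref{large}, if $|n|$ is large then every
nonzero section of every positive power of $L\otimes M^n$ has at least $g$ distinct
zeros of height $\geq cn^2$, where $c>0$ is independent of $n$ and of the section.
As a consequence, every curve of genus $g$ over $\Qb$ has an embedding in $\PP^3$,
defined over $\Qb$, for which no surface meets it in fewer than $g$ points
(Corollary \ref{space}).

These results come from Theorem \ref{cone}, which concerns the images of a
subvariety of an abelian variety under all real homomorphisms of bounded norm. Its
proof splits a sequence of points according to the orders of magnitude of their
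heights, and applies the inequality of Theorem \ref{key} to the pieces. The
Diophantine step follows the method of Vojta \cite{V} and Faltings \cite{F}, of
which R\'emond \cite{R1} gave a general form. The idea of controlling real
homomorphisms by Ax's theorem is due to Habegger \cite{Hab} and R\'emond \cite{R2}.
The nonstandard language for heights goes back to Robinson and Roquette \cite{RR}.

The closest recent work is the preprint \cite{O}, which announces a proof of the
Zilber--Pink conjecture for abelian varieties over $\Qb$. In Theorem \ref{signs} we
show that it implies, in characteristic zero, a stronger conjecture of Koll\'ar in
which the coefficients may have either sign (\cite{Ko}, Conjecture 17). This gives a
second route to bundles with $\nu(L)=g$. It does not give Theorem \ref{large}, where
the total number of zeros is unbounded. No other result of this paper depends on
\cite{O}. We claim no priority for the auxiliary estimates of section 2 over those
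used in work on the Zilber--Pink conjecture. We do not settle either conjecture in
positive characteristic, and our constants are not effective.

From now on all fields have characteristic zero. We fix an embedding
$\Qb\subset\C$, and $h$ denotes the absolute logarithmic Weil height.

\section{General results}

In this section and the next, abelian varieties are defined over $\Qb$ unless
otherwise stated. Each abelian variety $B$ is given a symmetric very ample line
bundle $\cL$, and products are given the product bundle. The N\'eron--Tate height
$|y|^2=\hat h_{\cL}(y)$ defines a Euclidean norm on $B_\R:=B(\Qb)\otimes\R$, and the
Riemann form of $\cL$ defines a Hermitian norm on the complex vector space $\Lie B$.

An element $\varphi$ of $\Hom(B,B')_\R$ acts on $B_\R$, and faithfully on $\Lie B$.
The element $\varphi^\dagger\in\Hom(B',B)_\R$ defined by the polarizations is its
adjoint for both actions. We have $|\varphi y|\leq\|\varphi\|\,|y|$, where
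$\|\varphi\|$ is the operator norm on $\Lie B$. The orthogonal projection onto
$\varphi(\Lie B)$ is a real polynomial in $\varphi\varphi^\dagger$ without constant
term, so it belongs to $\End(B')_\R$.

Fix a nonprincipal ultrafilter on $\mathbb N$. Limits, the symbols $o$, $O$,
$\asymp$, and the words ``almost all $n$'' refer to this ultrafilter. The index $n$
of a sequence is usually omitted. Let $\cH(B)$ be the space of bounded sequences in
$B_\R$ modulo those tending to zero, with the norm $\lim|\cdot|$. It contains $B_\R$.
For $\xi\in\cH(B)$ put
$$V(\xi):=\bigcap\,\{\ker\varphi\;:\;\varphi\in\End(B)_\R,\ \varphi\xi=0\}
\subset\Lie B.$$

\begin{lemma}\label{V}
The orthogonal projection $e_\xi$ with kernel $V(\xi)$ belongs to $\End(B)_\R$, and
$e_\xi\xi=0$. Moreover $V(\varphi\xi)=\varphi V(\xi)$ for every
$\varphi\in\Hom(B,B')_\R$.
\end{lemma}

\begin{proof}
Let $\varphi_1,\ldots,\varphi_r$ be a basis of the annihilator of $\xi$, and put
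$\psi=\sum\varphi_i^\dagger\varphi_i$. Then $\ker\psi=V(\xi)$, and $e_\xi$ is a
polynomial in $\psi$ without constant term. This proves the first assertion.

A real homomorphism $\chi$ with source $B$ kills $\xi$ if and only if it kills
$V(\xi)$. Indeed, if $\chi\xi=0$ then $\chi^\dagger\chi$ kills $V(\xi)$, and if
$\chi V(\xi)=0$ then $\chi=\chi e_\xi$. Thus an element of $\End(B')_\R$ kills
$\varphi\xi$ if and only if it kills $\varphi V(\xi)$. The latter space is the image
of $\varphi(1-e_\xi)$, hence is the kernel of an element of $\End(B')_\R$. The second
assertion follows.
\end{proof}

We call $x\in B_\R$ \emph{nondegenerate} if $\varphi x\neq 0$ for every nonzero
$\varphi\in\End(B)_\R$. There is then $c>0$ such that
\begin{equation}\label{nondeg}
|\varphi x|\geq c\|\varphi\|\quad\text{for all }\varphi\in\End(B)_\R.
\end{equation}
By Poincar\'e reducibility, a point of $B(\Qb)$ is nondegenerate if and only if its
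multiples are Zariski dense, in agreement with the Introduction. Such points exist,
because every nonzero abelian variety has infinite rank over $\Qb$ (see \cite{FJ}).

Let $\KK$ be the ultrapower of $\Qb$. A point of $B(\KK)$ is thus a sequence in
$B(\Qb)$, taken modulo the ultrafilter. A \emph{scale} is a sequence $H$ of positive
real numbers tending to infinity. The elements $a\in\KK$ with $h(a)=o(H)$,
respectively $h(a)=O(H)$, form algebraically closed subfields $\KK_{o(H)}$ and
$\KK_{O(H)}$ containing $\Qb$.

\begin{definition}
Let $B\neq 0$. A point $y\in B(\KK)$ is \emph{pure of scale $H$} if
$|\varphi y|^2\asymp H$ for every nonzero homomorphism $\varphi$ from $B$ to an
abelian variety. A \emph{chain} is a point $y=(y_1,\ldots,y_m)$ of
$B=B_1\times\cdots\times B_m$, with $m\geq 0$, such that $y_i$ is pure of scale $H_i$
and $H_i=o(H_{i+1})$. Let $Y_i\subset B_i$ be the subvariety over $\KK_{o(H_i)}$ with
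generic point $y_i$. The \emph{locus} and the \emph{direction} of the chain are
$$Z:=Y_1\times\cdots\times Y_m\subset B_\KK,\qquad
\xi:=\big(y_1/\sqrt{H_1},\ldots,y_m/\sqrt{H_m}\big)\in\cH(B).$$
\end{definition}

Note that $\dim Y_i\geq 1$, since $|y_i|^2$ is not $o(H_i)$, and that $\xi\neq 0$ if
$m\geq 1$.

\begin{lemma}\label{split}
Let $Y\subset B$ be a closed subset defined over $\Qb$, let $y\in Y(\KK)$, and let
$H_0$ be a scale. There is an isogeny $B\to B_0\times B_1\times\cdots\times B_m$
sending $y$ to a point $(y_0,y_1,\ldots,y_m)$ such that:
\begin{enumerate}
\item[\rm i)] $|y_0|^2=o(H_0)$;
\item[\rm ii)] $(y_1,\ldots,y_m)$ is a chain whose scales satisfy $H_0=O(H_i)$ and
$H_i=O(|y|^2)$;
\item[\rm iii)] the locus of this chain has dimension $\leq\dim Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We obtain i) and ii) by induction on $\dim B$. If $|y|^2=o(H_0)$, take $m=0$.
Otherwise $H:=|y|^2$ is a scale and $H_0=O(H)$. The elements $\varphi\in\End(B)_\Q$
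with $|\varphi y|^2=o(H)$ form a proper left ideal, which is generated by an
idempotent $e$. Suitable multiples of $e$ and $1-e$ define an isogeny
$B\to B'\times B''$, $y\mapsto(y',y'')$, with $B''\neq 0$ and $|y'|^2=o(H)$.

Suppose that a homomorphism $\varphi$ with source $B''$ satisfies
$|\varphi y''|^2=o(H)$. Then $\varphi^\dagger\varphi(1-e)$ lies in the ideal, so it is
unchanged by right multiplication by $e$. It is therefore zero, whence $\varphi=0$.
Thus $y''$ is pure of scale $H$, and we apply the induction hypothesis to $y'$.

For iii), observe that $y_1,\ldots,y_{i-1}$ are rational over $\KK_{o(H_i)}$. Hence
$\dim Y_i$ is at most the transcendence degree of $y_i$ over
$\Qb(y_1,\ldots,y_{i-1})$. The sum of these degrees is at most $\dim Y$.
\end{proof}

We shall need three known results. The first is Ax's theorem.

\begin{theorem}[\cite{A}]\label{Ax}
Let $B$ be a complex abelian variety, $W\subset\Lie B$ a linear subspace, and
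$\Lambda\subset W$ a germ of complex submanifold at $0$. Assume that $\exp\Lambda$
lies in no proper abelian subvariety. Then the Zariski closure of $\exp\Lambda$ has
dimension at least $\dim B-\dim W+\dim\Lambda$.
\end{theorem}

The second is a consequence of Yuan's arithmetic bigness theorem, in its adelic form.

\begin{theorem}[\cite{Y}, \cite{YZ}]\label{Yuan}
Let $\overline\cM$ and $\overline\cN$ be nef adelic $\Q$-line bundles on a projective
variety of dimension $d$ over a number field. If
$\overline\cM^{\,d+1}>(d+1)\,\overline\cM^{\,d}\cdot\overline\cN$, then some positive
multiple of $\overline\cM-\overline\cN$ has a nonzero section of supremum norm
$\leq 1$ at every place.
\end{theorem}

Let $F$ be a nonzero form over $\Qb$ of multidegree $(\delta_1,\ldots,\delta_m)$ on
$\PP^{d_1}\times\cdots\times\PP^{d_m}$. Its height $h(F)$ is that of the projective
point given by its coefficients. Its \emph{index} at a point $w$ is the least value of
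$\sum|\iota_i|/\delta_i$ over the monomials $z_1^{\iota_1}\cdots z_m^{\iota_m}$ in its
Taylor expansion at $w$. Here $z_i$ is a system of affine coordinates on $\PP^{d_i}$
centred at $w_i$, and $\iota_i$ is a multi-index. The third result is the following
form of Faltings' product theorem.

\begin{theorem}[\cite{F}, \cite{E}]\label{product}
Given $m\geq 2$, $d_1,\ldots,d_m\geq 1$ and $\sigma>0$, there is $c>0$ with the
following property. If $\delta_i/\delta_{i+1}\geq c$ for all $i<m$, and $F$ has index
$\geq\sigma$ at a $\Qb$-point $w$, then for some $i$ the point $w_i$ is a zero of a
nonzero form on $\PP^{d_i}$ of degree $\leq c$ and height
$\leq c\,(h(F)+\delta_1+\cdots+\delta_m)/\delta_i$.
\end{theorem}

In \cite{E} one obtains a proper subvariety through $w_i$ with such bounds. The form
is obtained by specializing its Chow form.

\section{The dimension of the locus of a chain}

Let $y=(y_1,\ldots,y_m)$ be a chain in $B=\prod B_i$, with locus $Z=\prod Y_i$ and
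direction $\xi$. Put $d_i=\dim Y_i$ and $d=\dim Z$. For $\varphi\in\End(B)_\R$ we
denote by $\varphi^*\cL$ the nef real class whose Riemann form is the pull-back of
that of $\cL$. We begin with a statement of Vojta--Faltings type.

\begin{prop}\label{Vojta}
If $m\geq 1$, then $(e_\xi^*\cL)^d\cdot Z=0$.
\end{prop}

\begin{proof}
Assume that this number is positive. Embed $B_i$ by its bundle $\cL_i$. After a
linear change of coordinates over $\Q$, the projection
$\pi_i=(X_0:\cdots:X_{d_i})\colon Y_i\to\PP^{d_i}$ is a finite morphism. Since $y_i$
is generic, $X_0(y_i)\neq 0$ and $\pi_i$ is \'etale at $y_i$. Moreover,
\begin{equation}\label{generic}
\text{no nonzero form with coefficients in $\KK_{o(H_i)}$ vanishes at $\pi_i(y_i)$.}
\end{equation}
We shall contradict \eqref{generic}. Let $z_i$ be the local coordinates on $Y_i$
obtained by centring $X_1/X_0,\ldots,X_{d_i}/X_0$ at $y_i$.

By spreading out, for almost all $n$ the equations of $Y_i$ define an irreducible
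subvariety of $B_i$ over $\Qb$ with the same intersection numbers, on which $\pi_i$
is finite, and \'etale at $y_i$. We keep the notation $Y_i$, $Z$ for these varieties.
Fix a number field $k_0$ over which the $B_i$, their embeddings and all endomorphisms
of $B$ are defined. For each $n$ we work over a number field $k\supset k_0$ over which
the remaining data are defined. Sums over the places $v$ of $k$ are weighted by
$[k_v:\Q_v]/[k:\Q]$, and arithmetic intersection numbers are divided by $[k:\Q]$.

By $c_v$ we denote various families of nonnegative numbers which are independent of
$n$, depend only on the place of $k_0$ below $v$, and vanish outside finitely many
places. Symmetric line bundles on abelian varieties are rigidified and carry their
canonical metrics \cite{Z}. These metrics are compatible with homomorphisms, and are
nef when the bundle is ample.

\smallskip
\emph{Step 1: comparison of metrics.} On $Y_i$ each coordinate $X_j$ satisfies a monic
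homogeneous equation over $\KK_{o(H_i)}[X_0,\ldots,X_{d_i}]$. Also, the canonical
metric of $\cL_i$ and the metric defined by $\max_j|X_j|_v$ agree up to a factor
$e^{\pm c_v}$. Hence the canonical metric on $Y_i$ agrees with the pull-back by $\pi_i$
of the maximum metric of $\cO(1)$ up to a factor $e^{\pm\gamma_{i,v}}$, where
\begin{equation}\label{gamma}
\gamma_{i,v}\geq 0,\qquad\textstyle\sum_v\gamma_{i,v}=o(H_i).
\end{equation}
The maximum metric is nef and has arithmetic self-intersection zero. Therefore
\begin{equation}\label{heightY}
0\leq\overline\cL_i^{\,d_i+1}\cdot Y_i\leq
(d_i+1)\deg(Y_i)\textstyle\sum_v\gamma_{i,v}=o(H_i).
\end{equation}

\smallskip
\emph{Step 2: polydiscs around $y$.} There are neighbourhoods $U_v$ of $0$ in
$B(\C_v)$, independent of $n$, with the following property. For every $\chi\in\End(B)$
and every $b\in B(\C_v)$, the bundle $\chi^*\cL$ has a nowhere vanishing analytic
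section $s_0$ on $b+U_v$ such that
\begin{equation}\label{osc}
\sup\log\|s_0\|_v-\inf\log\|s_0\|_v\leq c_v(1+\|\chi\|^2).
\end{equation}
For archimedean $v$ take a small ball. The curvature of $\chi^*\cL$ is translation
invariant, so $s_0$ can be chosen with $-\log\|s_0\|_v$ equal to a quadratic potential
of the curvature. For finite $v$ take an $\End(B)$-stable open subgroup, so small that
translations by it preserve the residue classes of the ambient projective space. For
all but finitely many $v$ we take the kernel of reduction. Then $s_0=\chi^*X_j$ will
do, where $X_j$ is a coordinate of largest absolute value at $\chi(b)$.

We claim that there are radii $0<\rho_{i,v}\leq 1$, all but finitely many equal to
$1$, and a constant $c_1>0$ independent of $n$, such that
\begin{equation}\label{radii}
\textstyle\sum_v\log(1/\rho_{i,v})\leq c_1H_i,
\end{equation}
and such that the inverse of the chart $z=(z_1,\ldots,z_m)$ is analytic on the polydisc
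$\{|z_i|_v<\rho_{i,v}\}$ and maps it into $y+U_v$.

Indeed, for $y'$ near $y_i$ on $Y_i$, let $w$ consist of the affine coordinates of
$y'$, centred at $y_i$, and of affine coordinates of $y'-y_i\in B_i$, centred at $0$.
Since $z_i$ is \'etale at $y_i$, the vector $w$ is the solution of a polynomial system
$$w=\ell(z_i)+Q(z_i,w),$$
where $\ell$ is linear and $Q$ has only terms of order $\geq 2$. The finitely many
coefficients of this system lie in $\KK_{O(H_i)}$. Let $A_v$ be the maximum of $1$ and
their $v$-adic absolute values, so that $\sum_v\log A_v=O(H_i)$. The contraction
principle gives the claim with $\rho_{i,v}=e^{-c_v}A_v^{-2}$, for a suitable family
$c_v$.

\smallskip
\emph{Step 3: a small section.} By our assumption there is $\kappa>0$ such that
$\|\varphi\|\leq 2$ and $(\varphi^*\cL)^d\cdot Z\geq 2\kappa$ for all $\varphi$ near
$e_\xi$. Fix a rational number $0<\varepsilon<1$ with
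$\varepsilon\,d\,5^{d-1}(\cL^d\cdot Z)\leq\kappa$. Since $e_\xi\xi=0$, we may then fix
$\varphi\in\End(B)_\Q$ near $e_\xi$ such that
\begin{equation}\label{phi}
|\varphi\xi|^2\leq\varepsilon|\xi|^2/2.
\end{equation}
These choices do not depend on $n$.

Put $H=H_m^2$ and $a_i=\lceil\sqrt{H/H_i}\,\rceil$. Then $a_i^2H_i/H\to 1$,
$a_i/a_{i+1}\to\infty$ and $\sum a_i^2=o(H)$. Let $\alpha\in\End(B)$ be multiplication
by $a_i$ on $B_i$, so that $\alpha y/\sqrt H$ represents $\xi$. In additive notation
set
$$\cM=(\varphi\alpha)^*\cL,\qquad\cN=\alpha^*\cL=\textstyle\sum a_i^2\cL_i,\qquad
P=\prod a_i^{2d_i}.$$
The $\Q$-line bundle $5\cN-\cM$ is ample. Thus $\overline\cM$, $\overline\cN$ and
$5\overline\cN-\overline\cM$ are nef. As $Z$ is a product, $\alpha_*Z$ is numerically
equivalent to $PZ$. Using also \eqref{heightY}, we get on $Z$
$$\cM^d\geq 2\kappa P,\qquad\varepsilon d\,\cM^{d-1}\cdot\cN\leq\kappa P,\qquad
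\overline\cM^{\,d}\cdot\overline\cN\leq 5^d\,\overline\cN^{\,d+1}=o(PH).$$
For $\beta>0$ let $\overline\cM(\beta)$ be obtained by multiplying the archimedean
metrics by $e^{-\beta}$. Since $\overline\cM^{\,d+1}\geq 0$, we have
$$\overline\cM(\beta)^{d+1}-(d+1)\,\overline\cM(\beta)^d\cdot\varepsilon\overline\cN
\;\geq\;(d+1)\big(\beta\kappa P-\varepsilon\,\overline\cM^{\,d}\cdot\overline\cN\big).$$
This is positive for a suitable $\beta=o(H)$. By Theorem \ref{Yuan} there are an
integer $D\geq 1$, depending on $n$ and as divisible as we wish, and a nonzero section
$s$ of $D(\cM-\varepsilon\cN)$ on $Z$ such that
\begin{equation}\label{small}
\textstyle\sum_v\log\sup\|s\|_v\leq\beta D.
\end{equation}

\smallskip
\emph{Step 4: the section vanishes at $y$ to high order.} Let $\sigma$ be the least
value of $\sum|\iota_i|/(Da_i^2)$ over the monomials $z^\iota$ in the expansion of $s$
at $y$, and let $\iota$ attain it. By minimality, the coefficient of $z^\iota$ does not
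depend on the trivialization. It is a nonzero $k$-rational element $\partial s$ of the
fibre at $y$. Cauchy's inequality and \eqref{osc} give
$$\log\|\partial s\|_v\leq\log\sup\|s\|_v+Dc_v\textstyle\sum_ia_i^2
+\sum_i|\iota_i|\log(1/\rho_{i,v}).$$
By the definition of the height, the sum over $v$ of the left-hand side is
$D(\varepsilon|\alpha y|^2-|\varphi\alpha y|^2)$. So \eqref{radii} and \eqref{small}
yield
$$\varepsilon|\alpha y|^2-|\varphi\alpha y|^2\leq o(H)+2c_1\sigma H.$$
Divide by $H$ and use \eqref{phi}. We find that
$\lim\sigma\geq\varepsilon|\xi|^2/(4c_1)>0$.

\smallskip
\emph{Step 5: the contradiction.} Choose a basis of sections of a very ample multiple
of $5\cN-\cM$ on $B$, and pull it back by multiplication by a large integer. This does
not increase the supremum norms, and one of the resulting sections is nonzero at $y$.
Replace this section and $s$ by suitable powers, which affects neither $\sigma$ nor
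\eqref{small}. We obtain a section $t$ of $D(5\cN-\cM)$ with $t(y)\neq 0$ and
$\sum_v\log\sup\|t\|_v\leq D$.

The degree $\Delta$ of $\pi=\prod\pi_i\colon Z\to\prod\PP^{d_i}$ is independent of $n$.
The norm of $st$ under $\pi$ is a nonzero form $F$ of multidegree
$\delta_i=(5-\varepsilon)\Delta Da_i^2$. The coefficients of a form are bounded by its
supremum norm for the maximum metric. Hence \eqref{gamma} and \eqref{small} give
$$h(F)+\delta_1+\cdots+\delta_m=o(DH).$$
Since $\pi$ is \'etale at $y$, the local ring of $Z$ at $y$ is normal, so $st$ divides
$\pi^*F$ there. Thus the index of $F$ at $\pi(y)$ is at least $\sigma/(5\Delta)$, which
is bounded away from zero.

Suppose $m\geq 2$. Then Theorem \ref{product} applies for almost all $n$. It gives an
$i$, which we may take independent of $n$, and a nonzero form of bounded degree
vanishing at $\pi_i(y_i)$, whose height is $o(DH)/\delta_i=o(H_i)$. This contradicts
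\eqref{generic}.

If $m=1$, add a factor $\PP^1$ and multiply $F$ by a coordinate of this factor. For
each $n$ choose the point of $\PP^1$ of such large height that the conclusion of
Theorem \ref{product} fails for it. The conclusion then holds for $i=1$, and we reach
the same contradiction.
\end{proof}

We can now prove the inequality on which the rest of the paper depends.

\begin{theorem}\label{key}
For every chain in $B$, with locus $Z$ and direction $\xi$, one has
$$\dim Z+\dim V(\xi)\geq\dim B.$$
\end{theorem}

\begin{proof}
We argue by induction on $\dim B$, the case $m=0$ being trivial. Put $V=V(\xi)$. Embed
a countable field of definition of the $Y_i$ into $\C$ over $\Qb$, and regard $Z$ as a
complex subvariety of $B$. The class $e_\xi^*\cL$ is represented by a semipositive
translation invariant form with kernel $V$. By Proposition \ref{Vojta} the $d$-th power
of this form vanishes on $Z$. So there is a dense open set $Z^\circ$ of smooth points
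on which $F_z:=T_zZ\cap V$ has constant dimension $f\geq 1$.

Let $B_i'\subset B_i$ be the smallest abelian subvariety whose Lie algebra contains the
$i$-th components of all vectors of all the $F_z$. Then $B':=\prod B_i'$ is nonzero.
Let $q\colon B\to B/B'$ be the quotient map. We claim that
\begin{equation}\label{fibre}
\dim Z-\dim q(Z)\geq\dim B'-\dim(V\cap\Lie B').
\end{equation}

Let $t\in\C^m$ act on $\Lie B=\bigoplus\Lie B_i$ by scalars. Let $G$ be an abelian
subvariety of $B$ which does not contain $B'$. The $t$ such that $tF_z\subset\Lie G$
for all $z\in Z^\circ$ form a linear subspace of $\C^m$, which is proper by the
definition of $B'$. There are only countably many $G$, so we may fix $t\in(\C^*)^m$
outside all these subspaces. For very general $z\in Z^\circ$ we then have
$tF_z\not\subset\Lie G$ for every such $G$. Fix such a point $z$, at which moreover the
fibre of $q|_Z$ has dimension $\dim Z-\dim q(Z)$.

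Since $Z$ and $B'$ are products, $t$ preserves $\Lie B'$ and the tangent spaces of $Z$.
Hence $T_{z'}Z\cap tV=tF_{z'}$ has dimension $f$ for all $z'$ near $z$. By the constant
rank theorem, the germ at $0$
$$\Lambda=\{u\in tV\;:\;z+\exp u\in Z\}$$
is a manifold, with tangent spaces $tF_{z'}\subset\Lie B'$. Therefore
$\Lambda\subset t(V\cap\Lie B')$. By the choice of $z$, the germ $\exp\Lambda$ lies in
no proper abelian subvariety of $B'$. As $z+\exp\Lambda$ lies in a fibre of $q|_Z$,
Theorem \ref{Ax} gives \eqref{fibre}.

The images of the $y_i$ in the nonzero quotients $B_i/B_i'$ form a chain, with locus
$q(Z)$ and direction $q\xi$. By Lemma \ref{V} and the induction hypothesis,
$$\dim q(Z)+\dim q(V)\geq\dim B-\dim B'.$$
Adding this to \eqref{fibre} completes the proof.
\end{proof}

\section{Zeros of sections}

We first apply Theorem \ref{key} to an arbitrary abelian variety.

\begin{theorem}\label{cone}
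Let $A$ and $B$ be abelian varieties over $\Qb$, let $Y\subset B$ be a closed subset
with $\dim Y<\dim A$, and let $x\in A_\R$ be nondegenerate. There are $\varepsilon>0$
and $\tau_0>0$ such that
$$|\lambda y-\tau x|\geq\varepsilon\tau$$
for all real $\tau\geq\tau_0$, all $y\in Y(\Qb)$ and all $\lambda\in\Hom(B,A)_\R$ with
$\|\lambda\|\leq 1$.
\end{theorem}

\begin{proof}
Put $g=\dim A$ and assume the contrary. For each $n$ we can then choose successively
$g+1$ triples $(\tau_j,y_j,\lambda_j)$ such that
$$|\lambda_jy_j-\tau_jx|<\tau_j/n,\qquad\tau_j\geq n\,(1+|y_1|+\cdots+|y_{j-1}|).$$
Apply Lemma \ref{split} to $y_j\in Y(\KK)$ with the scale $\tau_j^2$. We get a point of
height $o(\tau_j^2)$ and a chain in an abelian variety $B^{(j)}$, with direction
$\xi_j$. By the choice of the $\tau_j$, these $g+1$ chains, placed one after another,
form a chain in $B^*=\prod B^{(j)}$. Its direction is $\xi=(\xi_j)$, and its locus has
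dimension at most $(g+1)(g-1)$. By Theorem \ref{key},
\begin{equation}\label{upper}
\dim B^*-\dim V(\xi)\leq g^2-1.
\end{equation}

Let $\eta_j$ be the bounded sequence defining $\xi_j$. Since $\|\lambda_j\|\leq 1$, the
point of height $o(\tau_j^2)$ contributes $o(1)$ to $\lambda_jy_j/\tau_j$. So there is
a sequence $\mu_j$ in $\Hom(B^{(j)},A)_\R$, possibly unbounded, with
$\mu_j\eta_j\to x$.

For almost all $n$ the map $\mu_j$ is surjective on Lie algebras. Otherwise the
orthogonal projection $e$ killing its image would satisfy $\|e\|=1$ and $ex\to 0$,
contrary to \eqref{nondeg}. We may therefore put
$$S_j=(\mu_j\mu_j^\dagger)^{-1/2}\in\End(A)_\R,\qquad u_j=S_j\mu_j.$$
Then $u_ju_j^\dagger=1$, and $|S_jx-u_j\eta_j|=o(\|S_j\|)$. As $u_j\eta_j$ is bounded,
\eqref{nondeg} shows that $S_j$ is bounded. Replace $S_j$ and $u_j$ by their limits. We
still have $u_ju_j^\dagger=1$, and now $u_j\xi_j=S_jx$.

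Thus $u=\prod u_j\colon\Lie B^*\to\Lie A^{g+1}$ is surjective, and $u\xi=Sx$, where
$S=(S_j)\in\Hom(A,A^{g+1})_\R$. By Lemma \ref{V} the space $uV(\xi)=SV(x)$ has
dimension at most $g$. Hence $V(\xi)$ has codimension at least $(g+1)g-g=g^2$. This
contradicts \eqref{upper}.
\end{proof}

Now let $C$ be a smooth projective curve of genus $g\geq 2$, with Jacobian
$J=\Pic^0(C)$, and let $L$ be a line bundle of degree $d>0$ on $C$. Consider the
morphism
$$j\colon C\to J,\qquad j(p)=\cO_C(dp)\otimes L^{-1}.$$
Over $\Qb$ the function $|j(p)|^2$ is a height on $C$ attached to an ample class.

\begin{theorem}\label{large}
Let $C$ and $L$ be defined over $\Qb$, and let $x\in J_\R$ be nondegenerate. There are
$\varepsilon>0$ and $\tau_0>0$ with the following property. If $\tau\geq\tau_0$ and
$M\in J(\Qb)$ satisfies $|M-\tau x|\leq\varepsilon\tau$, then every nonzero section of
every positive power of $L\otimes M$ has at least $g$ distinct zeros $p$ with
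$|j(p)|\geq\varepsilon\tau$.

In particular, let $M$ be nondegenerate. There is $c>0$ such that, for all large $|n|$,
every nonzero section of every positive power of $L\otimes M^n$ has at least $g$
distinct zeros with $|j(p)|^2\geq cn^2$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{cone} to $A=J$, $B=J^{g-1}$ and $Y=j(C)^{g-1}$, and call the
resulting constants $2\varepsilon$ and $\tau_0$. Let $\sum m_pp$ be the divisor of a
nonzero section of $(L\otimes M)^m$, and put $r_p=m_p/(md)$. Then $r_p\geq 0$,
$\sum r_p=1$, and
$$M=\textstyle\sum_pr_p\,j(p)\quad\text{in }J_\R.$$
Suppose that at most $g-1$ zeros satisfy $|j(p)|\geq\varepsilon\tau$. Their
contribution to the sum has the form $\lambda y$, with $y\in Y(\Qb)$ and
$\|\lambda\|\leq 1$. The contribution of the other zeros has norm $<\varepsilon\tau$.
Hence $|\lambda y-\tau x|<2\varepsilon\tau$, a contradiction. For the last assertion
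take $x=\pm M$ and $\tau=|n|$.
\end{proof}

We come to the main result, which is Koll\'ar's conjecture in characteristic zero.

\begin{theorem}\label{main}
Let $C$ be a smooth projective curve of genus $g\geq 2$ over an algebraically closed
field $K$ of characteristic zero, and let $L$ be a line bundle of degree $d>0$ on $C$.
Then $\nu(L)\leq g$, and the following hold:
\begin{enumerate}
\item[\rm i)] If $M\in\Pic^0(C)$ is nondegenerate, then $\nu(L\otimes M^n)=g$ for all
but finitely many $n\in\mathbb Z$.
\item[\rm ii)] Let $\Gamma\subset\Pic^0(C)$ be a finitely generated subgroup containing
a nondegenerate element. Then the $M\in\Gamma$ with $\nu(L\otimes M)=g$ have density
$1$, when $\Gamma$ is ordered by any norm on $\Gamma\otimes\R$.
\item[\rm iii)] The line bundles with $\nu=g$ are Zariski dense in $\Pic^d(C)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The map $C^g\to\Pic^{gd}(C)$, $(p_i)\mapsto\cO_C(dp_1+\cdots+dp_g)$, is surjective by
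Jacobi inversion. Its image contains $L^g$, so $\nu(L)\leq g$.

Assume first that $K=\Qb$. Then i) follows from Theorem \ref{large}. For ii), let
$\varphi_1,\ldots,\varphi_r$ be a basis of $\End(J)_\R$. The degenerate vectors
$x\in\Gamma\otimes\R$ form the zero set $\Sigma$ of the Gram determinant of
$\varphi_1x,\ldots,\varphi_rx$. This is a nonzero homogeneous polynomial in $x$. By
Theorem \ref{large} and compactness, a closed cone meeting $\Sigma$ only at $0$
contains only finitely many $M\in\Gamma$ with $\nu(L\otimes M)<g$. The complement of
such a cone can be given arbitrarily small solid angle. This proves ii).

In general, spread out $C$, $L$ and $\Gamma$ over an integral $\Q$-variety $S$, over
which all endomorphisms of $J$ are defined. In case i) we take for $\Gamma$ the group
generated by $M$. We may assume that $S$ is finite and \'etale over an open subset of an
affine space. Let $s\in S(\Qb)$ lie over a rational point outside a suitable thin set.
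By N\'eron's theorem, specialization at $s$ is injective on $\End(J)\cdot\Gamma$ (see
\cite{S}, \S 11.1). Moreover the image of Galois on an $\ell$-adic Tate module does not
drop, so that $\End(J_s)_\Q=\End(J)_\Q$ (see \cite{S}, \S 10.6, and \cite{N}, \S 1).
Hence nondegenerate elements of $\Gamma$ specialize to nondegenerate elements.

For fixed multiplicities, the set of points of $S$ over which \eqref{abel} has a
solution is closed, by properness. Thus $\nu$ does not increase under specialization,
and i) and ii) follow from the case of $\Qb$. Finally, nondegenerate bundles exist over
$K$ by \cite{FJ}, so iii) follows from i).
\end{proof}

\section{Examples and complements}

\begin{corollary}\label{space}
Let $C$ be as in Theorem {\rm\ref{main}}, for instance a curve over $\Qb$. For every
$d\geq g+3$ there is an embedding $C\subset\PP^3_K$ of degree $d$ such that every
surface meets $C$ in at least $g$ distinct points, and some surface meets it in exactly
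$g$ points.
\end{corollary}

\begin{proof}
A general line bundle of degree $d\geq g+3$ is very ample (\cite{Har}, IV.6.1 and its
proof). By Theorem \ref{main}, iii) there is a very ample $L$ of degree $d$ with
$\nu(L)=g$. Embed $C$ by four general sections of $L$. For $m\gg 0$ every section of
$L^m$ is cut out by a surface, and both assertions follow.
\end{proof}

\begin{corollary}
Let $X$ be a smooth projective variety over $\Qb$, of dimension $e\geq 1$ and
irregularity $q$. There is a zero-cycle $z$ of degree $1$ on $X$ such that every
effective cycle rationally equivalent to a positive multiple of $z$ has at least $q/e$
distinct points.
\end{corollary}

\begin{proof}
We may assume $q>e$. Let $a\colon X\to A$ be an Albanese morphism, let $k$ be the
largest integer $<q/e$, and let $x\in A(\Qb)$ be nondegenerate. Choose $z$ of degree $1$
with $a(z)=nx$. A cycle as in the statement with at most $k$ points would express $nx$
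as a convex combination of $k$ points of $a(X)$. For large $n$ this contradicts Theorem
\ref{cone}, applied to $Y=a(X)^k\subset A^k$.
\end{proof}

\begin{example}
In Theorem \ref{main}, i) it is not enough that $M$ have infinite order. Let
$f\colon C\to E$ be a double cover of an elliptic curve, with $g\geq 3$. Let $L$ and $M$
be the pull-backs of a bundle of degree $1$ and of a non-torsion bundle of degree $0$.
Every $L\otimes M^n$ is the class of a fibre of $f$, so $\nu(L\otimes M^n)\leq 2$.
\end{example}

\begin{example}
The same statement fails for rational sections. Assume that $J$ is simple, and choose
$p,p'\in C$ such that $M=\cO_C(p-p')$ has infinite order. Then $M$ is nondegenerate.
With $L=\cO_C(p)$, every $L\otimes M^n$ is represented by the divisor $(n+1)p-np'$,
which involves only two points.
\end{example}

Conjecture 17 of \cite{Ko} predicts that most points nevertheless admit no short
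representation, even with coefficients of either sign. We deduce this from the
Zilber--Pink theorem announced in \cite{O}, in the following form.

\medskip
\noindent{\bf (ZP)} \emph{Let $X$ be an irreducible subvariety of an abelian variety
over $\Qb$, and let $T$ be the smallest torsion coset containing $X$. The points of $X$
lying in torsion cosets of codimension $>\dim X$ in $T$ are not Zariski dense in $X$.}

\begin{theorem}\label{signs}
Assume {\rm(ZP)}. Let $A$ be an abelian variety of dimension $g$ over an algebraically
closed field $K$ of characteristic zero, and let $Z_1,\ldots,Z_r\subset A$ be
subvarieties with $\sum\dim Z_i<g$. Put $N=rg+1$, and let
$x=(x_0,\ldots,x_{N-1})\in A^N(K)$ have Zariski dense multiples. Then, for all but
finitely many $n\in\mathbb Z$, the equation
$$k\,(x_0+nx_1+\cdots+n^{N-1}x_{N-1})=m_1z_1+\cdots+m_rz_r$$
has no solution with $k,m_i\in\mathbb Z$, $k\neq 0$ and $z_i\in Z_i(K)$.
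\end{theorem}

\begin{proof}
By specialization, as in the proof of Theorem \ref{main}, we may assume $K=\Qb$.
Suppose that there are solutions for infinitely many $n$. Each gives a point
$P_n=(z_1,\ldots,z_r,x)\in A^{r+N}$ and a homomorphism
$\varphi_n\colon A^{r+N}\to A$ killing $P_n$, namely the difference of the two sides of
the equation. Let $X\subset\prod Z_i\times\{x\}$ be a minimal closed subset containing
$P_n$ for infinitely many $n$. It is irreducible, of dimension $<g$. The smallest
torsion coset containing $X$ is a translate of an abelian subvariety $G$.

If $P_n\in X$ and $\varphi_n(G)=A$, then $P_n$ lies in a torsion coset of codimension
$g$ in this translate. By (ZP) and the minimality of $X$, this happens for only
finitely many $n$. So there are $N$ distinct values of $n$ with $\varphi_n(G)\neq A$.
For each of them choose a nonzero $e_n\in E:=\End(A)_\Q$ with $e_n\varphi_n|_G=0$.

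In the left $E$-module $\Hom(G,A)_\Q$, let $\zeta_1,\ldots,\zeta_r$ and
$\pi_0,\ldots,\pi_{N-1}$ be the coordinate projections. Since $x$ has dense multiples,
$G$ maps onto $A^N$, so the $\pi_i$ are linearly independent over $E$. By Vandermonde,
so are the $N$ elements $v_n=\sum n^i\pi_i$. Thus the $N$ nonzero submodules $Ee_nv_n$
form a direct sum. They all lie in $E\zeta_1+\cdots+E\zeta_r$, which has length at most
$rg<N$. This is a contradiction.
\end{proof}

\begin{remark}
The set of points of $A(K)$ no nonzero multiple of which has the form $\sum m_iz_i$ is
stable under translation by torsion points. Under the hypotheses of Theorem
\ref{signs} it is therefore Zariski dense. Solutions with $k=0$ cannot be excluded,
since the $Z_i$ may contain torsion points.
\end{remark}

{\small
\begin{thebibliography}{99}

\bibitem{A} J. Ax, Some topics in differential algebraic geometry I: Analytic subgroups
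of algebraic groups, Amer. J. Math. \textbf{94} (1972), 1195--1204.

\bibitem{E} J.-H. Evertse, An explicit version of Faltings' Product Theorem and an
improvement of Roth's lemma, Acta Arith. \textbf{73} (1995), 215--248.

\bibitem{F} G. Faltings, Diophantine approximation on abelian varieties, Ann. of Math.
\textbf{133} (1991), 549--576.

\bibitem{FJ} G. Frey and M. Jarden, Approximation theory and the rank of abelian
varieties over large algebraic fields, Proc. London Math. Soc. \textbf{28} (1974),
112--128.

\bibitem{Hab} P. Habegger, Intersecting subvarieties of abelian varieties with algebraic
subgroups of complementary dimension, Invent. Math. \textbf{176} (2009), 405--447.

\bibitem{Har} R. Hartshorne, \textit{Algebraic Geometry}, Graduate Texts in Math.
\textbf{52}, Springer (1977).

\bibitem{Ko} J. Koll\'ar, What determines a variety?, arXiv:2002.12424 (2020).

\bibitem{KLOS} J. Koll\'ar, M. Lieblich, M. Olsson and W. Sawin, \textit{What Determines
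an Algebraic Variety?}, Ann. of Math. Studies \textbf{216}, Princeton Univ. Press (2023).

\bibitem{N} R. Noot, Abelian varieties---Galois representation and properties of ordinary
reduction, Compositio Math. \textbf{97} (1995), 161--171.

\bibitem{O} OpenAI, The abelian Zilber--Pink conjecture, preprint (September 24, 2026),
\texttt{github.com/openai/math}.

\bibitem{R1} G. R\'emond, In\'egalit\'e de Vojta g\'en\'eralis\'ee, Bull. Soc. Math. France
\textbf{133} (2005), 459--495.

\bibitem{R2} G. R\'emond, Intersection de sous-groupes et de sous-vari\'et\'es III,
Comment. Math. Helv. \textbf{84} (2009), 835--863.

\bibitem{RR} A. Robinson and P. Roquette, On the finiteness theorem of Siegel and Mahler
concerning Diophantine equations, J. Number Theory \textbf{7} (1975), 121--176.

\bibitem{S} J.-P. Serre, \textit{Lectures on the Mordell--Weil Theorem}, Vieweg (1989).

\bibitem{V} P. Vojta, Siegel's theorem in the compact case, Ann. of Math. \textbf{133}
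(1991), 509--548.

\bibitem{Y} X. Yuan, Big line bundles over arithmetic varieties, Invent. Math.
\textbf{173} (2008), 603--649.

\bibitem{YZ} X. Yuan and S.-W. Zhang, \textit{Adelic Line Bundles on Quasi-projective
Varieties}, arXiv:2105.13587.

\bibitem{Z} S.-W. Zhang, Small points and adelic metrics, J. Algebraic Geom. \textbf{4}
(1995), 281--300.

\end{thebibliography}}

\end{document}
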